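\documentclass{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\boxedtext}[2]{\fbox{\begin{minipage}{0.93\textwidth}\medskip\centerline{\textbf{#1}}\medskip #2\medskip\end{minipage}}}

\title{$n$ Copies of a Total Function for the Price of One:\\ A Polynomial Failure of the Deterministic XOR Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a two-player function $f$, let $f^n$ be the task of evaluating $f$ on $n$ input pairs, and let $f^{\oplus n}$ be the parity of the $n$ answers. Handling the pairs one at a time costs $n\cdot D(f)$ bits, where $D$ denotes deterministic communication complexity. For total functions, the largest published saving over this protocol is a small constant factor, while the general lower bound, dating from 1995, is only about $n\sqrt{D(f)}$.

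We show that essentially the entire factor of $n$ can be saved. For every $n$ there is a total Boolean function $f$ on $\mathrm{poly}(n)$-bit inputs with $D(f)\ge n^4$ and $D(f^{\oplus n})\le D(f^n)\le(1+o(1))\cdot D(f)$. The same functions have amortized complexity $\widetilde O(D(f)^{3/4})$. Hence every direct sum theorem and every XOR lemma for deterministic communication must suffer a polynomial loss.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Given $f:\mathcal X\times\mathcal Y\to\{0,1\}$, write $f^n$ for the function that maps $n$ input pairs to the list of their values, and $f^{\oplus n}$ for the parity of this list. Any method for computing $f$ computes both at $n$ times the cost. A \emph{direct sum theorem} says that this is nearly optimal for $f^n$, and an \emph{XOR lemma} says the same of $f^{\oplus n}$. Sawettamalya and Yu \cite{SY25} asked which resources obey an XOR lemma, and proved one for information complexity. We study the most basic resource in the two-player model: the number $D(f)$ of bits that Alice, holding $x$, and Bob, holding $y$, must exchange to compute $f(x,y)$ deterministically.

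\begin{question}\label{q:main}
Is $D(f^n)$ close to $n\cdot D(f)$ for every total function $f$? If not, is there at least some factor $\alpha(n)>1$ such that $D(f^n)\ge\alpha(n)\cdot D(f)$ for every total $f$?
\end{question}

The direct sum problem for communication was raised by Karchmer, Raz and Wigderson \cite{KRW95} in connection with circuit depth. Its version for total functions has been studied since \cite{FKNN95,KKN95}. It appears as an open problem in \cite{KN97,Bra22} and, most recently, in \cite{CKMS26}. Totality matters here. With a promise on the inputs, savings have been known from the start \cite{FKNN95}. For a total function, a protocol has to be correct on every pair of inputs.

\subsection{Our Results}

We answer both parts of Question~\ref{q:main} in the negative.

\begin{theorem}[$n$ Copies for the Price of One]\label{thm:one}
There is a universal constant $c_1$ such that for every $n\ge2$ there is a total Boolean function $f$, on inputs of at most $n^{c_1}$ bits, with $D(f)\ge n^4$ and
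\[
D(f)\;\le\;D(f^{\oplus n})\;\le\;D(f^n)\;\le\;\Big(1+\frac{c_1}{\log n}\Big)\cdot D(f).
\]
\end{theorem}

The first two inequalities hold for every function, so the saving is optimal up to the lower-order term. The theorem also rules out composition theorems in terms of $D(f)$: for \emph{every} function $h$ of $n$ bits, $h\circ f^n$ costs at most $(1+o(1))D(f)$.

In Theorem~\ref{thm:one} the number of copies is polynomially related to $D(f)$. This gives a polynomial gap that persists for arbitrarily many copies.

\begin{theorem}[Polynomial Gap]\label{thm:poly}
There are a universal constant $c_2$ and total Boolean functions $f$ with arbitrarily large $D(f)$ such that, for all $n\ge D(f)^{1/4}$,
\[
D(f^{\oplus n})\;\le\;D(f^n)\;\le\;c_2\,n\cdot D(f)^{3/4}\log^5 D(f).
\]
\end{theorem}

Together with the lower bound of \cite{FKNN95}, this places the worst-case exponent between $1/2$ and $3/4$. We do not determine it exactly. Our functions are explicit except for one set system of polynomial size, which is chosen at random.

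\subsection{XOR Lemmas for Other Resources}

The other standard resources behave differently. Information complexity obeys an XOR lemma \cite{SY25}, which Sherstov \cite{She26} has made tight up to constant factors. Randomized communication, once it exceeds a constant, grows by a factor of at least $\sqrt n$ up to logarithms, even at exponentially small advantage \cite{BBCR10,IR24a}. Better bounds hold for few rounds \cite{Yu22,IR24a}.

These results pass through a measure that adds up over copies. Theorem~\ref{thm:poly} shows that no such measure captures deterministic communication up to subpolynomial factors. If $\nu\le D$ and $\nu(f^n)=\Omega(n\cdot\nu(f))$ for all $f$ and $n$, then $\nu(f)=\widetilde O(D(f)^{3/4})$ on our functions.

\section{Related Work}

The sequence $D(f^n)$ is subadditive, so $D(f^n)/n$ converges to its infimum $\overline D(f)$, the \emph{amortized} complexity of $f$. Earlier work approaches the following question from both sides.

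\begin{question}
How far below $D(f)$ can $\overline D(f)$ be when $f$ is total?
\end{question}

\subsection{The Square-Root Lower Bound}

\begin{theorem}[\cite{FKNN95}]
Every total Boolean function $f$ on $m$-bit inputs has $\overline D(f)\ge\sqrt{D(f)/2}-\log m-O(1)$.
\end{theorem}

The proof extracts from a protocol for $f^n$ a small cover of $f$ by monochromatic rectangles. It then turns the cover into a protocol, which squares the cost \cite{AUY83}. Iyer and Rao \cite{IR24b} obtained an XOR lemma along related lines:
\[
D(f^{\oplus n})\ \ge\ n\cdot\Big(\frac{\Omega(D(f))}{\log\rk(f)}-\log\rk(f)\Big),
\]
where $\rk(f)$ is the rank of the sign matrix of $f$. Iyer \cite{Iye25} extended this to other outer functions. Since $\log\rk(f)\le D(f^{\oplus n})/n$, Theorem~\ref{thm:poly} shows that the denominator cannot be replaced by $(\log\rk(f))^{\delta}$ for any $\delta<1/3$.

\subsection{Saving Communication}

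Feder, Kushilevitz, Naor and Nisan \cite{FKNN95} gave a \emph{partial} function on $m$-bit inputs with complexity $\Theta(\log m)$ and amortized complexity $O(1)$. The work closest to ours is that of Mackenzie and Saffidine \cite{MS25}. They constructed total functions with $D(f^n)\le(1-\varepsilon)\,n\,D(f)$ for a small constant $\varepsilon>0$ and large $n$, and left open whether more than a constant factor can be saved. Their saving comes from the integrality of message lengths. Ours has a different source, which we describe next.

\section{Technical Overview}

Both theorems follow from one family of functions.

\begin{lemma}[Main Technical Lemma]\label{lem:main}
For every sufficiently large power of two $k$ there is a total Boolean function $f$, on inputs of at most $k^9$ bits, such that
\begin{enumerate}
\item[(1)] $D(f^n)\le(1+O(1/\log k))\cdot k^4$ for every $n\le k/\log^5k$, and
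\item[(2)] $D(f)\ge(1-96/\log k)\cdot k^4$.
\end{enumerate}
\end{lemma}

We ignore logarithmic factors in the rest of this overview.

\subsection{Comparing Many Pairs at Once}

Suppose the players hold $\Lambda$-bit integers, are promised that $x\le y$, and must decide whether $x=y$. This takes $\Lambda$ bits, since no two of the inputs $(x,x)$ can share a transcript. Yet many such pairs cost hardly more than one. The players scan the digits from the most significant down, and compare the \emph{sum} of the current digit over all pairs that have agreed so far. Under the promise all differences have the same sign, so they cannot cancel. This is the principle behind Berger's codes for one-sided errors \cite{Ber61}.

Two obstacles stand between this observation and a total function.
\begin{enumerate}
\item[(a)] A protocol for a single copy can batch its own comparisons in the same way.
\item[(b)] Without the promise, one pair with $x>y$ can corrupt the answers for other pairs. If we instead write the promise into the definition of $f$, the players must verify it, at $\Lambda$ bits per pair.
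\end{enumerate}

\subsection{Our Approach: Vouching for a Few Locks}

The input of $f$ hides a linked list of $k^2$ nodes in a pool of $k^5$. Each pointer costs $k^2$ bits to compute, but has a certificate of size $k$. The input also contains $k^5$ \emph{sheets}, each of which claims to hold a certificate for every level of the list. Finally, each node carries a \emph{lock}: a few comparisons of $k^2$-bit integers whose outcomes spell the name of a sheet. A lock works as intended if that sheet has a correct certificate for the node.

A single copy pays $k^2$ bits per level, whether it computes the pointer or opens the lock. It cannot batch locks, because it does not know which lock comes next. In contrast, $k$ copies can open their current locks together and check $k$ certificates, all for $k^2$ bits. This deals with obstacle (a).

For obstacle (b), we limit the damage done by faulty locks while verifying very few of them. The last pointer of the list names a sheet $c$. For $f$ to be $1$, this sheet must be entirely correct, and the locks must work at a set $O_c$ of about $k$ levels, for which we say that $c$ \emph{vouches}. Checking this costs only $k^3$ bits. We choose the sets so that any $k$ levels meet all but fewer than $k$ of them.

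Whenever a joint opening gives a useless answer, the players can exhibit a faulty lock in some copy for $k^2$ bits. Once a copy has shown $k$ faulty locks, fewer than $k$ sheets remain possible for it. That copy then abandons its locks and takes its certificates from those sheets. Repairs therefore cost $k^3$ bits per copy, which $k$ copies can afford.

\subsection{Key Differences from Cheat Sheets and Lifting}

Pointers and tables of certificates are standard tools for building total functions \cite{GPW18,ABK16,ABB16}. In those constructions, the certificate covers everything on which the fast protocol relies. Here it cannot, since certifying all locks would cost as much as the whole single-copy protocol. The vouching sets, which form a disperser \cite{Sip88}, let it cover only about a $1/k$ fraction of the locks.

For the lower bound we use the Raz--McKenzie simulation \cite{RM99}, in the form given by Chattopadhyay, Kouck\'y, Loff and Mukhopadhyay \cite{CKLM19}. It handles pointers and sheets. It cannot handle locks, precisely because locks can be batched. We therefore run the simulation for about $k^2$ bits at a time, separately for each value that the two players might \emph{share} in the current lock. Many values produce the same run. We then give Alice one of these values and Bob another, and so set the lock to name any sheet we like after the bits have been sent.

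\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:function} defines $f$. Section~\ref{sec:lemmas} collects the tools. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two parts of Lemma~\ref{lem:main}, and Section~\ref{sec:final} derives the theorems. Three standard lemmas are proved in Appendix~\ref{app:missing}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base two, and $[a]=\{0,\dots,a-1\}$. The \emph{density} of a subset of a finite set is the fraction of elements it contains. Throughout, $k$ is a sufficiently large power of two, and all hidden constants are absolute.

A deterministic protocol is a binary tree, whose vertices we call \emph{positions}. At each inner position one player sends a bit that depends on that player's input. Each leaf is labeled with an output, and the cost is the depth of the tree. An input of one player is \emph{consistent} with a position if, at each of that player's turns on the way from the root, it sends the bit leading to the position. If both inputs are consistent with a leaf, the protocol reaches that leaf.

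We use the subadditivity of the Shannon entropy $H$ and two further standard facts.

\begin{fact}[Pinsker]\label{fact:pinsker}
A distribution $P$ on a finite set $\Sigma$ gives every event a probability within $\sqrt{(\log|\Sigma|-H(P))/2}$ of its density.
\end{fact}

\begin{fact}[Chebyshev]\label{fact:cheb}
A sum $X$ of pairwise independent indicator variables with $\mathbb E X>0$ satisfies $\Pr[X=0]\le1/\mathbb EX$.
\end{fact}

\section{Formalizing the Function}\label{sec:function}

\begin{table}[H]
\centering
\begin{tabular}{|l|l|}
\hline
$r=k^2$ & length of the list\\
$N=k^5$ & number of nodes, and also of sheets\\
$\ell=\log N$ & length of a name in $[N]$\\
$w=16\log k$ & slack parameter\\
$\Lambda=k^2+3w$,\quad $M=2^\Lambda$ & length and range of the integers in a lock\\
$b=2\log^2k$,\quad $q=2^b$,\quad $\Gamma=\F_q^3$ & gadget parameters\\
\hline
\end{tabular}
\caption{The parameters of $f$.}
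\end{table}

\subsection{Variables, Nodes, Sheets and Locks}

\paragraph{Variables.} A \emph{variable} is a bit $g(x,y)$, where Alice holds $x\in\Gamma$, Bob holds $y\in\Gamma$, and
\[
g(x,y)=1\iff x_1y_1+x_2y_2+x_3+y_3=1 .
\]
Distinct variables have separate inputs. The players can evaluate a variable with $3b+1$ bits.

\paragraph{Nodes.} There are $N$ \emph{nodes}, each consisting of $\ell$ arrays of $k\times k$ variables. An array has value $1$ if it contains an all-ones row, and value $0$ otherwise. The $\ell$ values of a node $v$ spell its \emph{pointer} $\mathrm{next}(v)\in[N]$. A \emph{certificate} for an array is a list of $k$ cells: an all-ones row for the value $1$, or a zero from each row for the value $0$.

\paragraph{Sheets.} There are $N$ \emph{sheets}, each with $r$ \emph{entries}. An entry consists of $\ell(1+2k\log k)$ variables, which encode a claimed value and a list of $k$ cells for each of $\ell$ arrays. The entry is \emph{correct} for a node if each list is a certificate for the claimed value in the corresponding array of that node.

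\paragraph{Locks.} Every node also has a \emph{lock}, in which Alice holds $(x_1,\dots,x_\ell)$ and Bob holds $(y_1,\dots,y_\ell)$, both in $\Sigma=[M]^\ell$. The lock is \emph{legal} if $x_j\le y_j$ for all $j$. The \emph{key} of a legal lock is the name in $[N]$ whose $j$-th bit is $1$ exactly when $x_j<y_j$.

\medskip
Let $\V$ be the set of all variables. Each player's input is an arbitrary element of $\Gamma^{\V}\times\Sigma^{[N]}$. Both $|\V|$ and the input length are $O(k^8\log^4k)$, and hence at most $k^9$. Direct counting gives the following costs.

\begin{fact}\label{fact:costs}
The players can
\begin{itemize}
\item \emph{compute} the pointer of a given node with $O(k^2\log^3k)$ bits;
\item \emph{test} whether a given entry is correct for a given node with $O(k\log^4k)$ bits, learning the pointer if it is;
\item \emph{open} a given lock, learning the outcome ($<$, $=$ or $>$) of each comparison, with $O(k^2\log k)$ bits.
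\end{itemize}
\end{fact}

\subsection{Vouching Sets and the Definition of \texorpdfstring{$f$}{f}}

\begin{lemma}\label{lem:vouch}
There are sets $O_c\subseteq[r]$ for $c\in[N]$, each of size at most $8k\log k$, such that every $Z\subseteq[r]$ of size $k$ is disjoint from $O_c$ for fewer than $k$ values of $c$.
\end{lemma}

\begin{proof}
Form each $O_c$ from $8k\log k$ independent uniform draws. It misses a fixed $Z$ with probability $(1-1/k)^{8k\log k}\le k^{-8}$. There are at most $k^{2k}$ sets $Z$ and at most $k^{5k}$ ways to choose $k$ values of $c$. So the statement fails with probability at most $k^{2k+5k-8k}<1$.
\end{proof}

Fix such sets once and for all.

\begin{definition}\label{def:f}
Given an input, let $v_0=0$ and $v_{d+1}=\mathrm{next}(v_d)$ for $d\in[r]$. A sheet is \emph{correct at level $d$} if its entry $d$ is correct for $v_d$. Level $d$ is \emph{good} if the lock of $v_d$ is legal and the sheet named by its key is correct at level $d$. Otherwise the level is \emph{bad}.

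Let $c=v_r$, read as the name of a sheet. Then $f=1$ if sheet $c$ is correct at every level and every level in $O_c$ is good. Otherwise $f=0$.
\end{definition}

The definition assigns a value to every pair of inputs, so $f$ is total.

\section{Useful Facts and Lemmas}\label{sec:lemmas}

The first lemma is the source of the saving. It assumes no promise. Instead, it lets the players trace a wrong answer back to a pair with $x>y$.

\begin{lemma}[Batch Comparison]\label{lem:batch}
Let the players hold at most $k$ pairs $(x_i,y_i)\in[M]^2$. With $(1+O(1/\log k))k^2$ bits they can find a set $P$ of indices with the following properties.
\begin{enumerate}
\item[(i)] $x_i\ne y_i$ for every $i\in P$.
\item[(ii)] If they later learn an index $i\notin P$ with $x_i<y_i$, then with $O(k^2\log k)$ further bits they can find an index $i'$ with $x_{i'}>y_{i'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
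Write all numbers with $\lceil\Lambda/\log^2k\rceil$ digits of $\log^2k$ bits each. To \emph{check} a set of indices at a digit, Alice sends the sum of that digit over the set, and Bob says whether his sum is the same. A check costs at most $\log^2k+\log k+1$ bits.

Start with $P=\emptyset$ and process the digits from the most significant down. At each digit, check the complement of $P$. If the sums agree, move to the next digit. If they differ, repeatedly halve the set, keeping a half on which the sums differ. This finds an index whose two digits differ. Add it to $P$ and check the complement again. There are at most $\lceil\Lambda/\log^2k\rceil+k(\log k+1)$ checks in total, which gives the stated cost. Property (i) is clear.

For (ii), define $\hat x_j$ and $\hat y_j$ as follows. If $j\in P$, zero out in $x_j$ and $y_j$ the digit at which $j$ joined $P$ and all less significant digits. If $j\notin P$, change nothing. The indices that keep a given digit are exactly those in the last check at that digit, where the sums agreed. Hence $\sum_j\hat x_j=\sum_j\hat y_j$.

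Now let $i\notin P$ and $x_i<y_i$. Then $\sum_{j\ne i}\hat x_j>\sum_{j\ne i}\hat y_j$. By halving the index set at most $\log k$ times, at $O(\Lambda)$ bits each time, the players find $i'$ with $\hat x_{i'}>\hat y_{i'}$. Both numbers were truncated at the same digit, so $x_{i'}>y_{i'}$.
\end{proof}

The remaining lemmas serve the lower bound. The \emph{delaying rule} for an array answers $1$ for a variable unless it is the last unanswered variable of its row, in which case it answers $0$.

\begin{fact}\label{fact:delay}
If fewer than $k^2$ variables of an array have been answered, all by the delaying rule, then the array can be completed to either value.
\end{fact}

\begin{proof}
Every fully answered row contains a zero. Some row is not fully answered, and it contains only ones so far. Setting all remaining variables to $0$ gives the value $0$, and setting them all to $1$ gives the value $1$.
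\end{proof}

\begin{lemma}[Choosing the Key]\label{lem:shift}
Let $\Xi\subseteq\Sigma$ have density greater than $\ell/M$, and let $j\in[N]$. There are $\xi,\xi'\in\Xi$ such that the lock in which Alice holds $\xi$ and Bob holds $\xi'$ is legal and has key $j$.
\end{lemma}

\begin{proof}
View $j$ as a vector $z\in\{0,1\}^\ell$. If $z=0$, take $\xi=\xi'$. Otherwise map each $\xi\in\Xi$ to $\xi-\delta z$, where $\delta=\min\{\xi_i:z_i=1\}$. Every image lies in $\Sigma$ and has a zero coordinate, so there are at most $\ell M^{\ell-1}<|\Xi|$ images. Two elements with the same image can be ordered so that $\xi'-\xi$ is a positive multiple of $z$.
\end{proof}

\begin{definition}
Let $F\subseteq\V$, $G\subseteq[N]$ and $A\subseteq\Gamma^F\times\Sigma^G$. Write $\mu(A)$ for the density of $A$.
\begin{itemize}
\item For $i\in F$, let $A_{-i}$ be the projection of $A$ that deletes coordinate $i$. The \emph{fiber} of $a'\in A_{-i}$ is the set of $u\in\Gamma$ that complete $a'$ to an element of $A$.
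\item $A$ is \emph{thick} if it is nonempty and, for every $i\in F$, every fiber has density at least $k^3/q$ in $\Gamma$.
\item A variable $i\in F$ is \emph{sparse} for $A$ if $|A|<2^{-b/2}\,|\Gamma|\,|A_{-i}|$.
\item For $v\in G$ and $\xi\in\Sigma$, the \emph{restriction} $A|_{v=\xi}$ keeps the elements whose coordinate $v$ equals $\xi$ and then deletes that coordinate. The value $\xi$ is \emph{typical} for $A$ at $v$ if $\mu(A|_{v=\xi})\ge\mu(A)/2$.
\end{itemize}
\end{definition}

A nonempty restriction of a thick set is thick, because its fibers are fibers of the original set. The next two lemmas adapt the thickness and projection lemmas of \cite{RM99,CKLM19}, and the third is a routine entropy estimate. Their proofs are in Appendix~\ref{app:missing}.

\begin{lemma}[Thickening]\label{lem:thick}
If $A$ is nonempty and has no sparse variable, then every subset of $A$ of size at least $|A|/2$ contains a thick set of size at least $|A|/4$.
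\end{lemma}

\begin{lemma}[Projection]\label{lem:project}
There are sets $U_\omega,V_{\omega,z}\subseteq\Gamma$, indexed by $\omega\in\F_q^4$ and $z\in\{0,1\}$, such that $g=z$ on $U_\omega\times V_{\omega,z}$ and the following holds. Let $A,B\subseteq\Gamma^F\times\Sigma^G$ be thick, let $i\in F$ and $z\in\{0,1\}$, and put
\[
A'=\{a_{-i}:a\in A,\ a_i\in U_\omega\},\qquad B'=\{a_{-i}:a\in B,\ a_i\in V_{\omega,z}\}.
\]
With probability at least $1-4/k^3$, a uniform $\omega$ \emph{succeeds}, meaning that:
\begin{itemize}
\item $A'$ and $B'$ are thick, with $\mu(A')\ge\mu(A)/2$ and $\mu(B')\ge\mu(B)/2$;
\item if $i$ is sparse for $A$ then $\mu(A')\ge2^{b/2-1}\mu(A)$, and likewise for $B$.
\end{itemize}
\end{lemma}

\begin{lemma}[Typical Values]\label{lem:typical}
If $\mu(A)\ge2^{-\Phi}$, then for all but at most $32\Phi$ nodes $v\in G$, at least three quarters of the values in $\Sigma$ are typical for $A$ at $v$.
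\end{lemma}

\section{Obtaining a Protocol for \texorpdfstring{$f^n$}{n Copies}}\label{sec:upper}

We prove part (1) of Lemma~\ref{lem:main}. Let $n\le k/\log^5k$. The $n$ copies walk down their lists together. For each copy the players keep a set $Z$ of levels known to be bad, initially empty. At the moment $|Z|$ reaches $k$, they form the \emph{shortlist} $\{c:O_c\cap Z=\emptyset\}$ of that copy. By Lemma~\ref{lem:vouch} it has fewer than $k$ sheets.

\begin{figure}[H]
\centering
\boxedtext{Protocol for $f^n$}{
For $d=0,\dots,r-1$, knowing $v_d$ in every unfinished copy:
\begin{enumerate}
\item For each unfinished copy with $|Z|=k$, test entry $d$ of the sheets on its shortlist one at a time, until one is correct for $v_d$. Delete the sheets that fail. If the shortlist is or becomes empty, the copy finishes with output $0$.
\item Let $R$ be the set of copies with $|Z|<k$. While $R$ is nonempty:
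\begin{enumerate}
\item Apply Lemma~\ref{lem:batch} to all pairs in the locks of the nodes $v_d$ of the copies in $R$. The \emph{guess} of a copy is the name whose $j$-th bit is $1$ exactly when its $j$-th pair lies in $P$.
\item For each copy in $R$, test entry $d$ of the guessed sheet. If all tests pass, leave the loop.
\item Otherwise find a copy in $R$ for which level $d$ is bad (Claim~\ref{clm:bad}). Add $d$ to its set $Z$, compute its pointer directly, and remove it from $R$.
\end{enumerate}
\end{enumerate}
Finally, for each unfinished copy, let $c=v_r$. Test all entries of sheet $c$. At each level in $O_c$, open the lock and, if it is legal, test the entry that it names. Output the value given by Definition~\ref{def:f}.}
\caption{The joint protocol. Step 2(a) involves at most $n\ell\le k$ pairs.}
\end{figure}

\begin{claim}\label{clm:bad}
If a test fails in Step 2(b), the players can find a copy in $R$ for which level $d$ is bad, using $O(k^2\log k)$ bits.
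\end{claim}

\begin{proof}
Open the lock of a copy whose test failed. If the lock is illegal, or if its key equals the guess, then level $d$ is bad for this copy.

Otherwise the lock is legal and its key differs from the guess. By Lemma~\ref{lem:batch}(i) and legality, each of its pairs in $P$ has $x<y$. So it must have a pair outside $P$ with $x<y$, and the players have just learned which one. Lemma~\ref{lem:batch}(ii) now yields a pair with $x>y$. The lock containing that pair is illegal, so level $d$ is bad for its copy.
\end{proof}

\begin{claim}
The protocol computes $f^n$.
\end{claim}

\begin{proof}
Every pointer is either computed directly or read from an entry that passed its test. So the players always know the true nodes $v_d$, and the final step gives the right output.

It remains to consider a copy that finishes in Step 1. Suppose its value is $1$, and let $c=v_r$. All levels in $Z$ are bad and all levels in $O_c$ are good, so $c$ is placed on the shortlist. Sheet $c$ is correct at every level, so it is never deleted. Thus the shortlist is never empty, and only copies of value $0$ finish in Step 1.
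\end{proof}

\begin{claim}
The protocol costs at most $(1+O(1/\log k))k^4$ bits.
\end{claim}

\begin{proof}
Each execution of Step 2(c) adds a new level to a set $Z$ of size less than $k$. Hence there are at most $nk$ executions. By Claim~\ref{clm:bad} and Fact~\ref{fact:costs}, together they cost
\[
nk\cdot O(k^2\log^3k)=O(k^4/\log k).
\]
Steps 2(a) and 2(b) are executed at most $r+nk=(1+O(1/\log k))k^2$ times. Each execution costs at most
\[
(1+O(1/\log k))k^2+n\cdot O(k\log^4k)=(1+O(1/\log k))k^2 .
\]
Step 1 makes at most $r+k$ tests per copy over the whole protocol. The final step makes at most $2r$ tests and opens at most $8k\log k$ locks per copy. These contribute $n\cdot O(k^3\log^4k)=O(k^4/\log k)$.
\end{proof}

\section{Obtaining a Lower Bound for \texorpdfstring{$f$}{f}}\label{sec:lower}

We prove part (2) of Lemma~\ref{lem:main}. Let $\Pi$ be a protocol of cost $C<(1-96/\log k)k^4$. We will find a leaf of $\Pi$ that is reached both by a $1$-input and by a $0$-input of $f$. To do so we walk down $\Pi$ in $r$ \emph{epochs}, building one level of the list in each.

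\subsection{States and Steps}

A \emph{state} has a common part and one part for each player. The \emph{common part} consists of:
\begin{itemize}
\item a position of $\Pi$;
\item a set $F\subseteq\V$ of free variables;
\item for each \emph{answered} variable $i\notin F$, a bit $z_i$ and sets $U_i,V_i\subseteq\Gamma$ with $g=z_i$ on $U_i\times V_i$;
\item \emph{committed} values for some variables, agreeing with the answers wherever both exist;
\item a set $G\subseteq[N]$ of \emph{unused} nodes, and two numbers $\Phi_A,\Phi_B$.
\end{itemize}
\emph{Alice's part} is a set $A\subseteq\Gamma^F\times\Sigma^G$ together with a lock input $x_v\in\Sigma$ for each $v\notin G$. \emph{Bob's part} is a set $B$ and lock inputs $y_v$ of the same form. We maintain the following invariant, along with its mirror image for Bob.

\begin{quote}
\textbf{Invariant for Alice.} The set $A$ is thick and $\mu(A)\ge2^{-\Phi_A}$. Every element of $A$ extends to a full input of Alice that is consistent with the position, lies in $U_i$ at every answered variable $i$, and equals $x_v$ at the lock of every $v\notin G$.
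\end{quote}

It is crucial that each player's invariant makes no reference to the other player's part.

Initially the position is the root, $F=\V$, $G=[N]$, the sets $A$ and $B$ are full, $\Phi_A=\Phi_B=0$, and nothing is committed. During epoch $d$ there is a current node $v_d$, and the state changes by the steps in Figure~\ref{fig:steps}. All arbitrary choices within a step follow a fixed rule. Query steps read their values of $\omega$, in order, from a \emph{tape} of $k^2$ elements of $\F_q^4$.

\begin{figure}[H]
\centering
\boxedtext{One Step, from a Position That Is Not a Leaf}{
\textbf{Message step (weight $1$).} This applies when no variable is sparse for $A$ or for $B$. Say Alice is to speak; the other case is symmetric.
\begin{enumerate}
\item Fix an extension of each element of $A$ as in the invariant. Move to a child position chosen by at least half of these extensions.
\item Replace $A$ by a thick set of at least $|A|/4$ of the corresponding elements (Lemma~\ref{lem:thick}). Add $2$ to $\Phi_A$.
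\end{enumerate}
\textbf{Query step (weight $w$).} Otherwise pick a player and a variable $i$ that is sparse for that player's set. Say it is Alice; the other case is symmetric.
\begin{enumerate}
\item If $i$ has a committed value, let $z_i$ be that value. If $i$ belongs to $v_d$, choose $z_i$ by the delaying rule. Otherwise let $z_i=0$.
\item Read the next $\omega$ and apply Lemma~\ref{lem:project} with $z=z_i$. If $\omega$ does not succeed, \emph{abort}.
\item Replace $A,B$ by $A',B'$, set $U_i=U_\omega$ and $V_i=V_{\omega,z_i}$, and remove $i$ from $F$. Add $1-b/2$ to $\Phi_A$ and $1$ to $\Phi_B$.
\end{enumerate}}
\caption{The two kinds of steps. Unless it aborts, each step preserves both invariants.}\label{fig:steps}
\end{figure}

\subsection{Building One Level}

Call a node $v\in G$ \emph{fresh} if none of its variables is answered or committed, and at least half of the values in $\Sigma$ are typical at $v$ for both $A$ and $B$. Epoch $d$ begins with a fresh node $v_d$. Initially $v_0=0$ is fresh.

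Let $\xi$ be typical at $v_d$ for both sets, and fix a tape. The \emph{run} on $\xi$ is defined as follows. Restrict both $A$ and $B$ to $v_d=\xi$, set $x_{v_d}=y_{v_d}=\xi$, remove $v_d$ from $G$, and add $1$ to each of $\Phi_A,\Phi_B$. This preserves the invariants. Then take steps until the position is a leaf or the steps of this run have total weight at least $k^2$. A run has weight less than $k^2+w$. It therefore has fewer than $k^2$ query steps, and the tape is long enough.

The \emph{history} of a run lists its steps in order, giving the bit sent in each message step and the player and variable picked in each query step. Given the tape, the history of a run that does not abort determines the common part of its final state.

\begin{claim}\label{clm:popular}
There are a tape and a set $\Xi\subseteq\Sigma$ of density greater than $\ell/M$ such that the runs on all $\xi\in\Xi$ are defined, do not abort, and have the same history.
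\end{claim}

\begin{proof}
Take a uniformly random tape. In a query step, $i$ and $z_i$ are chosen before $\omega$ is read. So the run on a fixed $\xi$ aborts with probability at most $k^2\cdot4/k^3\le1/2$. Since $v_d$ is fresh, for some tape at least a quarter of all $\xi\in\Sigma$ have a run that does not abort.

A history with $u$ message steps and $t$ query steps is specified by $u$ bits and $t$ triples. Each triple gives the number of earlier message steps, the player and the variable, so it has at most $(k^2+1)\cdot2\cdot k^9\le2^w$ values. Thus there are at most $2^{u+wt}\le2^{k^2+w}$ histories for each $(u,t)$. There are at most $(k^2+1)^2\le2^w$ pairs $(u,t)$. Hence some history is shared by a set of density at least
\[
2^{-k^2-2w-2}=2^{w-2}/M>\ell/M.\qedhere
\]
\end{proof}

\begin{figure}[H]
\centering
\boxedtext{Epoch $d$, Starting from a Fresh Node $v_d$}{
\begin{enumerate}
\item Fix a tape and a set $\Xi$ as in Claim~\ref{clm:popular}. All runs on $\Xi$ end with the same common part.
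\item Choose a sheet $j_d$ whose entry $d$ has no answered variable in this common part. By Lemma~\ref{lem:shift}, choose $\xi,\xi'\in\Xi$ that form a legal lock with key $j_d$.
\item Form the new state from the common part, Alice's part at the end of the run on $\xi$, and Bob's part at the end of the run on $\xi'$.
\item If $d<r-1$, let $v_{d+1}$ be a fresh node of the new state. If $d=r-1$, let $v_r\notin\{j_0,\dots,j_{r-1}\}$ name a sheet with no answered variable.
\item Commit all variables of $v_d$, extending their answers, so that $\mathrm{next}(v_d)=v_{d+1}$. Commit entry $d$ of sheet $j_d$ so that it is correct for $v_d$.
\end{enumerate}}
\caption{One epoch. If the position is already a leaf, the runs have no steps and the epoch proceeds in the same way.}\label{fig:epoch}
\end{figure}

Item 3 of Figure~\ref{fig:epoch} preserves both invariants, since each concerns only the common part and one player's part. It leaves $x_{v_d}=\xi$ and $y_{v_d}=\xi'$. So the lock of $v_d$ is legal with key $j_d$, and later epochs do not change it.

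\begin{claim}\label{clm:budget}
In every state that arises, $\Phi_A+\Phi_B\le4k^4$, and the number $Q$ of answered variables is at most $12k^4/b\le k^4$.
\end{claim}

\begin{proof}
The sum $\Phi_A+\Phi_B$ increases by $2$ at each of at most $C$ message steps, and by $2$ at the start of each of at most $r$ epochs. It changes by $2-b/2\le-b/3$ at each query step. It is nonnegative because densities are at most $1$. Hence
\[
0\le\Phi_A+\Phi_B\le2C+2r-bQ/3\le4k^4-bQ/3.\qedhere
\]
\end{proof}

\begin{claim}
All choices in Figure~\ref{fig:epoch} can be made.
\end{claim}

\begin{proof}
At most $k^4$ sheets contain an answered variable, and $k^4+r<N$. So $j_d$ and $v_r$ exist.

Next consider the fresh node. At most $r$ nodes are used, and only these contain committed variables. At most $k^4$ nodes contain an answered variable. By Lemma~\ref{lem:typical} and Claim~\ref{clm:budget}, all but $128k^4$ unused nodes have three quarters of their values typical for $A$ and three quarters typical for $B$. At such a node, half of the values are typical for both. Since $r+129k^4<N$, a fresh node exists.

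Finally, $v_d$ had no answered variable when the epoch began. Since then it has received fewer than $k^2$ answers, all by the delaying rule. By Fact~\ref{fact:delay}, it can be given any pointer. Entry $d$ of sheet $j_d$ has no answered variable, and earlier epochs committed only entries with smaller index. So this entry can be made correct.
\end{proof}

\subsection{Completing the Proof of Lemma~\ref{lem:main}}

After the $r$ epochs, the position is a leaf. Otherwise every epoch would have weight at least $k^2$, for a total of at least $k^4$. But by Claim~\ref{clm:budget} the total weight is at most
\[
C+wQ\ \le\ C+\frac{12w}{b}\,k^4\ =\ C+\frac{96}{\log k}\,k^4\ <\ k^4 .
\]

Every assignment to $\V$ that extends the answers is realized at this leaf. To see this, apply Lemma~\ref{lem:project} to the free variables one after another, each time with the desired value and a successful $\omega$. The sets stay thick, and their elements still extend to inputs as in the invariants. At the end both sets are nonempty. Extending one element of each gives a pair of inputs that reaches the leaf, has the desired value at every variable, and has lock inputs $(x_{v_d},y_{v_d})$ at each $v_d$ with $d\in[r]$.

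Now consider the assignments that extend both the answers and the commitments. In each resulting input, the list is $v_0,\dots,v_r$. Every level $d$ is good, since its lock is legal with key $j_d$ and sheet $j_d$ is correct at level $d$. No variable of sheet $c=v_r$ is answered or committed. If we make this sheet correct at every level, we get $f=1$. If we make one of its entries incorrect, we get $f=0$. Both inputs reach the same leaf, so $\Pi$ does not compute $f$. Together with Section~\ref{sec:upper}, this proves Lemma~\ref{lem:main}. \qed

\section{Proof of the Main Theorems}\label{sec:final}

Take $k$ large enough that $96/\log k\le1/2$. Lemma~\ref{lem:main} then gives $k^4/2\le D(f)=O(k^4)$.

\subsection{\texorpdfstring{$n$}{n} Copies for the Price of One}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $k$ be the least sufficiently large power of two with $k/\log^5k\ge n$, and let $f$ be the function of Lemma~\ref{lem:main}. Then $2n\le k\le n^{O(1)}$. So the inputs have length $n^{O(1)}$, and $D(f)\ge k^4/2\ge n^4$. Moreover,
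\[
\frac{D(f^n)}{D(f)}\le\frac{1+O(1/\log k)}{1-96/\log k}=1+O\Big(\frac1{\log n}\Big).
\]
A protocol for $f^n$ also determines $f^{\oplus n}$. Fixing all but one input pair of $f^{\oplus n}$ leaves $f$ or its negation. This gives the other two inequalities.
\end{proof}

\subsection{The Polynomial Gap}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $f$ be the function of Lemma~\ref{lem:main} for a large $k$, and put $n_0=\lfloor k/\log^5k\rfloor\le D(f)^{1/4}$. Split $n\ge n_0$ copies into at most $2n/n_0$ batches of at most $n_0$ copies each. Each batch costs $O(k^4)$ bits, so
\[
D(f^n)=O(nk^3\log^5k)=O\big(n\cdot D(f)^{3/4}\log^5D(f)\big).\qedhere
\]
\end{proof}

\appendix

\section{Missing Proofs}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:thick}]
Start from the given subset. As long as it has a fiber of density less than $k^3/q$ in some coordinate $i\in F$, delete all elements in that fiber. Each pair $(i,a')$ with $a'\in A_{-i}$ is used at most once. Since no variable is sparse for $A$, the number of deleted elements is at most
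\[
\sum_{i\in F}\frac{k^3}{q}\,|\Gamma|\,|A_{-i}|\ \le\ k^9\cdot\frac{k^3}{q}\cdot2^{b/2}\,|A|\ =\ k^{12-\log k}\,|A|\ \le\ \frac{|A|}4 .
\]
The remaining set has size at least $|A|/4$ and is thick.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:project}]
For $\omega=(\alpha,\beta,\gamma,\delta)$, define
\[
U_\omega=\{(t,\ \alpha t+\beta,\ \delta-\gamma t):t\in\F_q\},\qquad
V_{\omega,z}=\{(\gamma-\alpha u,\ u,\ z-\delta-\beta u):u\in\F_q\}.
\]
On $U_\omega\times V_{\omega,z}$ we have
\[
x_1y_1+x_2y_2+x_3+y_3=t(\gamma-\alpha u)+(\alpha t+\beta)u+(\delta-\gamma t)+(z-\delta-\beta u)=z,
\]
so $g=z$ there.

For uniform $\omega$, the $q$ points of $U_\omega$ are pairwise independent, and the point with parameter $t$ is uniform on the plane $x_1=t$. If $S\subseteq\Gamma$ has density at least $k^3/q$, then $|U_\omega\cap S|$ has mean $|S|/q^2\ge k^3$. By Fact~\ref{fact:cheb}, $U_\omega$ misses $S$ with probability at most $k^{-3}$. The same argument applies to $V_{\omega,z}$, using the planes $y_2=u$.

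An element of $A_{-i}$ lies in $A'$ exactly when $U_\omega$ meets its fiber. By Markov's inequality, $|A'|\ge|A_{-i}|/2$ except with probability $2/k^3$. The same holds for $B$. Suppose both events occur. We have
\[
\mu(A_{-i})=\mu(A)\cdot\frac{|\Gamma|\,|A_{-i}|}{|A|},
\]
where the last factor is at least $1$, and exceeds $2^{b/2}$ if $i$ is sparse for $A$. This gives the density bounds.

For thickness, let $a\in A$ have $a_i\in U_\omega$, and let $j\in F\setminus\{i\}$. Every element of $A$ that differs from $a$ only in coordinate $j$ also has its $i$-th coordinate in $U_\omega$. So, in coordinate $j$, the fiber of $A'$ through $a_{-i}$ contains the fiber of $A$ through $a$. Hence $A'$ is thick. The argument for $B'$ is identical.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Let $a$ be uniform on $A$, and let $P_v$ be the distribution of $a_v$. The entropy of $a$ is at least $|F|\log|\Gamma|+|G|\log|\Sigma|-\Phi$. By subadditivity,
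\[
\sum_{v\in G}\big(\log|\Sigma|-H(P_v)\big)\le\Phi .
\]
Every term is nonnegative, so at most $32\Phi$ terms exceed $1/32$.

Fix any other node $v$, and let $E$ be the set of values that are not typical at $v$. Write $\rho$ for the density of $E$. Since $\mu(A|_{v=\xi})=\mu(A)\,|\Sigma|\,P_v(\xi)$, every $\xi\in E$ has $P_v(\xi)<1/(2|\Sigma|)$. Thus $P_v(E)\le\rho/2$. By Fact~\ref{fact:pinsker}, $\rho-P_v(E)\le1/8$. It follows that $\rho\le1/4$.
\end{proof}

\end{document}
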